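\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{fact}[definition]{Fact}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ga}{\mathbb G_{\mathrm a}}
\newcommand{\gm}{\mathbb G_{\mathrm m}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\minus}{\smallsetminus}

\title{Existential Closedness of Large Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

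\begin{document}
\maketitle

\begin{abstract}
Zilber conjectured that every free and rotund variety meets the graph of
complex exponentiation. We prove this with $\exp(z)$ replaced by $(1+z/N)^N$,
for all sufficiently large $N$. The result comes from an estimate for the number
of points of a subvariety of $\gm^n\times\gm^n$ on the graph of the $N$-th power
map, a counterpart in characteristic zero of Hrushovski's estimate for the
Frobenius. It follows that ultraproducts of the power maps satisfy the analogue
of Zilber's strong closedness axiom. The conjecture for $\exp$ itself remains
open.
\end{abstract}

\section{Introduction}

An \emph{exponential point} is a point $(z,w)$ of $\ga^n\times\gm^n$ with
$w_i=\exp(z_i)$ for each $i$. After adding variables, any system of equations in
polynomials and exponentials asks for an exponential point on an algebraic
variety.

Haykazyan and Kirby \cite{HK} showed that an abstract exponential field is
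existentially closed precisely when all additively free varieties have such
points. The complex exponential field is not of this kind. For it, Zilber
\cite{Zilber} imposed a further condition on dimensions, called
\emph{rotundity}, and conjectured that every free and rotund variety has an
exponential point. By \cite{BK} this would make the complex exponential field
quasiminimal. The conjecture is known for varieties whose projection to $\ga^n$
is dominant \cite{BM,AKM} or is a curve \cite{MM}, and for products of a linear
space with a subvariety of $\gm^n$ \cite{Gallinaro}.

The exponential function is the limit of the polynomials $(1+z/N)^N$, and the
same question can be put for them. The equations are then algebraic, but
intersection theory does not answer the question, because all the points it
counts may lie at infinity. For instance, the surface given by $z_1=z_2$ and
$w_2=w_1+1$ is rotund and its generic translate meets the graph of $(1+z/N)^N$,
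yet the surface itself never does. We show that freeness is enough to prevent
this, so that Zilber's conjecture holds for these approximations, in every
dimension and with no further hypothesis. We do not prove the conjecture for
$\exp$: the solutions we find may tend to infinity with $N$.

The natural setting for the proof is the power map $x\mapsto x^N$ on $\gm$. In
characteristic $p$, with $N$ a power of $p$, the points of a variety on its graph
were counted by Hrushovski \cite{Hrushovski}. In characteristic zero the closest
earlier result is that of Dill and Gallinaro \cite{DG}. They show that a
geometrically non-degenerate subvariety of a torus meets all translates of a
subtorus of complementary dimension, unless the subtorus lies in one of finitely
many proper subtori. Their hypothesis excludes every product $X\times W$ of
proper subvarieties of $\gm^n$ of positive dimension, and also the equations
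$y_i=x_j$ which express iteration of the map. Non-real and irrational exponents
are covered by \cite{Gallinaro}, whose freeness hypothesis excludes integer
exponents.

\subsection*{Overview of the paper}

Section~2 collects the facts we need about degrees, differential forms and
integer points on definable sets.

In Section~3 we assign a level to each coordinate of a rotund subvariety
$V\subseteq\gm^n\times\gm^n$. This shows that the generic translate of $V$ has
$D_N\asymp N^e$ points on the graph of the $N$-th power, for an integer $e$, and
it gives an order in which the equations $y_i=x_i^N$ should be imposed
(Theorem~\ref{levels}).

In Section~4 we show that the solutions of an overdetermined system lie in
$O(N^\eps)$ cosets $x^m=b$ with $m$ bounded (Theorem~\ref{covering}).

Section~5 contains the main result, Theorem~\ref{main}. If $V$ is free and
rotund then it has $D_N+O(N^{e-1+\eps})$ simple points on the graph outside any
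given proper subvariety, and the estimate is uniform in algebraic families. The
proof imposes one equation at a time, and bounds the number of solutions lost at
infinity by the degree of a binomial on a curve.

In Section~6 we deduce the strong closedness axiom for ultraproducts of power
maps (Corollary~\ref{ultra}) and Zilber's conjecture for the approximations to
$\exp$ (Corollary~\ref{euler}). We end with an example of the arithmetic
difficulty which appears in the limit.

\section{Background}

\subsection{Varieties and degrees}

Varieties are over $\C$ unless another field is mentioned. We write $G=\gm^n$
and use coordinates $(x,y)$ on $G\times G$. For $m\in\Z^n$ we put
$x^m=\prod x_i^{m_i}$. For a positive integer $N$ let
\[
\delta_i=y_ix_i^{-N},\qquad \delta=(\delta_1,\dots,\delta_n),\qquad
\Gamma_N=\delta^{-1}(1),
\]
so $\Gamma_N$ is the graph of the $N$-th power map on $G$. The group
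$\mathrm{GL}_n(\Z)$ acts on $x$ and $y$ simultaneously and preserves $\Gamma_N$.

\begin{definition}
Let $V\subseteq G\times G$ be irreducible of dimension $n$. We call $V$
\emph{free} if no $x^m$ with $m\neq0$ is constant on $V$. We call it
\emph{rotund} if, for each subgroup $M\le\Z^n$, the functions $x^m,y^m$ for
$m\in M$ have transcendence degree at least $\rk M$ on $V$.
\end{definition}

A Laurent polynomial has \emph{complexity} at most $d$ if its exponents are at
most $d$ in absolute value, and a variety has complexity at most $d$ if it is the
zero set of such polynomials. We use without comment that irreducibility and
dimension are definable in families, and that constructions such as projections
and singular loci keep the complexity bounded.

For rational functions $g_1,\dots,g_n$ on $V$, let $\deg_V(g_1,\dots,g_n)$ be the
degree of $\C(V)$ over $\C(g_1,\dots,g_n)$ if this is finite, and $0$ otherwise.
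A fibre of $(g_1,\dots,g_n)$ contains at most this many smooth points at which
the map is \'etale, since such points persist in nearby fibres. The degree is
also the degree of $g_1$ on the generic curve cut out by $g_2,\dots,g_n$. Hence
\begin{equation}\label{subadd}
\deg_V(gh^a,g_2,\dots,g_n)\le\deg_V(g,g_2,\dots,g_n)+|a|\deg_V(h,g_2,\dots,g_n)
\end{equation}
for $a\in\Z$, and likewise in the other arguments.

The \emph{degree function} of $V$ is the restriction of $\deg_V$ to $n$-tuples of
monomials in $x,y$. It determines the transcendence degree of every set of
monomials on $V$, and so it determines whether $V$ is free or rotund.

\begin{fact}\label{finite}
The irreducible $n$-dimensional subvarieties of $G\times G$ of complexity at most
$d$ have only finitely many degree functions.
\end{fact}
\begin{proof}
By \cite[Theorem~1.1]{ST}, the degree function is determined by the
tropicalisation of $V$ with its multiplicities. Ideals generated in bounded
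degree have Gr\"obner bases of bounded degree for all orders, so only finitely
many Gr\"obner fans and multiplicities occur. See \cite[Chapters~2 and~3]{MS}.
\end{proof}

\subsection{Differential forms}

Let $F$ be a field of characteristic zero and $\Delta$ a set of derivations of
$F$, with common field of constants $F^\Delta$. We view the derivations as linear
functionals on $\Omega(F/F^\Delta)$. The following two statements make up the
proof of Ax's theorem.

\begin{fact}[\cite{Ax}]\label{ax}
\begin{enumerate}[(i)]
\item Closed forms which are annihilated by $\Delta$ and are linearly dependent
over $F$ are linearly dependent over $F^\Delta$.
\item If $a_i\in F^\Delta$, $g_i\in F^\times$ and $\sum a_i\,dg_i/g_i$ is exact,
then $\sum a_i\otimes g_i=0$ in
$F^\Delta\otimes_\Z(F^\times/(F^\Delta)^\times)$.
\end{enumerate}
\end{fact}

We need a consequence for transcendental exponents, in the spirit of \cite{BKW}.

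\begin{lemma}\label{power}
Let $\lambda\in F^\Delta$ be transcendental over $\Q$. Let
$x,y\in(F^\times)^j$ and $u\in F^j$ satisfy
\[\frac{\partial y_i}{y_i}-\lambda\frac{\partial x_i}{x_i}=\partial u_i
\qquad(\partial\in\Delta,\ 1\le i\le j),
\]
and let $M=\{m\in\Z^j: x^m\in F^\Delta\}$. Let $E\subseteq F$ be finitely
generated over $F^\Delta$ and contain $x,y,u$. If the restrictions of $\Delta$ to
$E$ span an $F$-vector space of dimension $r$, then
\[
\td(E/F^\Delta)\ge j-\rk M+r.
\]
\end{lemma}
\begin{proof}
Passing to monomials whose exponents span a complement of $M\otimes\Q$, we may
assume $M=0$. The forms $\omega_i=dy_i/y_i-\lambda\,dx_i/x_i-du_i$ are closed.
They lie in the annihilator of $\Delta$ in $F\otimes\Omega(E/F^\Delta)$, which
has dimension $\td(E/F^\Delta)-r$. So it is enough to show that they are linearly
independent over $F$.

If they are not, Fact~\ref{ax} gives a nonzero $a\in(F^\Delta)^j$ with
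$\sum a_i\otimes y_i=\lambda\sum a_i\otimes x_i$. Since $M=0$, there is a
homomorphism $F^\times/(F^\Delta)^\times\to\Q^j$ taking the $x_i$ to the standard
basis. Applying it, we find that $a$ is an eigenvector of a rational matrix with
eigenvalue $\lambda$, which is impossible.
\end{proof}

\subsection{Integer points}

Definability here refers to the o-minimal structure $\R_{\mathrm{an},\exp}$,
which has analytic cell decomposition \cite{DM}. We use the Pila--Wilkie theorem
in the following form.

\begin{fact}[{\cite[Theorem~3.6]{Pila}}]\label{blocks}
Given a definable family of subsets of $\R^n$ and $\eps>0$, there are a constant
$C$ and a second definable family of sets, called \emph{blocks}, with these
properties. Each block is a connected manifold contained in a real algebraic set
of the same dimension and of degree at most $C$. For each set $A$ in the first
family and each $H\ge1$, the integer points of $A$ of height at most $H$ are
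covered by at most $CH^\eps$ blocks contained in $A$.
\end{fact}

\section{Levels}

We first check that rotundity makes $\delta$ dominant for some exponent.

\begin{proposition}\label{dominant}
Let $V$ be rotund, over an algebraically closed field containing $\C$. Then there
is a nonzero integer $a$ such that the functions $y_ix_i^{-a}$ are algebraically
independent on $V$.
\end{proposition}
\begin{proof}
Let $F$ be the function field of $V$ and let $\lambda\in\C$ be transcendental.
Suppose the $n$ forms $dy_i/y_i-\lambda\,dx_i/x_i$ are linearly dependent. Then
they are annihilated by a nonzero derivation $\partial$ of $F$ over the base
field. Lemma~\ref{power} with $\Delta=\{\partial\}$ gives
$\td(F/F^\Delta)\ge n-\rk M+1$. But $F^\Delta$ contains $x^m$ and $y^m$ for
$m\in M$, so this contradicts rotundity.

Thus the determinant of the forms is a nonzero polynomial in $\lambda$, and it
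does not vanish at some nonzero integer.
\end{proof}

The next theorem gives the order of growth of the degree. Its second part says
that when $\delta_j$ varies and the other $\delta_i$ are fixed, the coordinates
$x_1,\dots,x_j$ vary much more slowly than $\delta_j$ does. The minimisation in
the proof is modelled on the combinatorial relaxation method for the degree of a
determinant \cite{Murota}.

\begin{theorem}\label{levels}
Let $V$ be rotund. After a change of coordinates in $\mathrm{GL}_n(\Z)$, there
are an integer $e\ge0$ and a constant $C$ such that for all $N\ge C$:
\begin{enumerate}[(i)]
\item $C^{-1}N^e\le\deg_V(\delta_1,\dots,\delta_n)\le CN^e$;
\item $\deg_V(x_i,\delta_1,\dots,\delta_{j-1},\delta_{j+1},\dots,\delta_n)
\le CN^{e-1}$ whenever $i\le j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Consider increasing sequences $\Lambda=(\Lambda_k)_{k\in\Z}$ of subspaces of
$\Q^n$ which are $0$ for small $k$ and $\Q^n$ for large $k$. Let
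$F_k\subseteq\C(V)$ be generated over $\C$ by the $x^m$ with
$m\in\Lambda_k\cap\Z^n$ and the $y^m$ with $m\in\Lambda_{k-1}\cap\Z^n$. Put
\[
e(\Lambda)=\sum_k\bigl(\td(F_k/\C)-\dim\Lambda_{k-1}\bigr).
\]
Almost all the terms are zero, and by rotundity none is negative. Choose
$\Lambda$ so that $e=e(\Lambda)$ is minimal.

Change coordinates so that there are integers $l_1\le\dots\le l_n$, the
\emph{levels}, with $\Lambda_k$ spanned by the basis vectors for which
$l_i\le k$. Give $x_i$ weight $l_i$ and $y_i$ weight $l_i+1$. Then $F_k$ is
generated by the coordinates of weight at most $k$. With
$n_k=\td(F_k/F_{k-1})$, summation by parts gives
\begin{equation}\label{e}
e=\sum_i(l_i+1)-\sum_kkn_k.
\end{equation}

\medskip\noindent\emph{Upper bounds.}
Among $n$ algebraically independent coordinates, at most $\td(F_k/\C)$ have
weight at most $k$. So their total weight is at least $\sum kn_k$. Expand the
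degrees in (i) and (ii) by \eqref{subadd}. Each resulting term is $N^a$ times the
degree of an $n$-tuple of coordinates, obtained by replacing $a$ of the
$\delta_h$ by $x_h$ and the others by $y_h$. In (i) this tuple has total weight
$\sum_h(l_h+1)-a$, so by \eqref{e} the term vanishes unless $a\le e$. In (ii) the
total weight is
\[
\sum_h(l_h+1)-a-1+(l_i-l_j),
\]
and $l_i\le l_j$, so the term vanishes unless $a\le e-1$.

\medskip\noindent\emph{The graded variety.}
Fix an algebraically closed field $\Omega$ containing $\C(V)$. Let $V_k$ be the
locus of the coordinates of weight $k$ over the algebraic closure of $F_{k-1}$,
regarded as a variety over $\Omega$. It has dimension $n_k$, so $V'=\prod_kV_k$
is an irreducible $n$-dimensional subvariety of $G\times G$ over $\Omega$. We
claim that $V'$ is rotund.

Let $M$ be a subspace of $\Q^n$, and put
$\Lambda'_k=\Lambda_{k-1}+(M\cap\Lambda_k)$. The fields attached to $\Lambda'$
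satisfy $F_{k-1}\subseteq F'_k\subseteq F_k$. Let $r_k=\td(F'_k/F_{k-1})$. Since
$\sum_k\dim(\Lambda_k/\Lambda'_k)=n-\dim M$, we get
\[
0\le e(\Lambda')-e(\Lambda)=\sum_k(r_k-n_k)+(n-\dim M)=\sum_kr_k-\dim M.
\]
Now on $V'$ consider the monomials $x^m$ with $m\in M\cap\Lambda_k$ and $y^m$
with $m\in M\cap\Lambda_{k-1}$. They depend only on the factors $V_h$ with
$h\le k$, and they have transcendence degree $r_k$ over the function field of the
factors with $h<k$. So the monomials $x^m,y^m$ for $m\in M$ have transcendence
degree at least $\sum r_k\ge\dim M$ on $V'$. This proves the claim.

\medskip\noindent\emph{Lower bound.}
By Proposition~\ref{dominant}, for some integer $a\neq0$ the functions
$y_ix_i^{-a}$ are algebraically independent on $V'$. Choose a valuation $w$ of
$\Omega(V')$, trivial on $\Omega$, for which their values are linearly
independent over $\Q$. Let $A_k$ be the $\Q$-span of the values of the
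coordinates of weight $k$. By Abhyankar's inequality $\dim A_k\le n_k$, while
$\sum A_k$ has dimension at least $n$. So $\dim A_k=n_k$ and the sum is direct.

The field $\Omega(V_k)$ contains a copy of $F_k$ over $F_{k-1}$. Restricting $w$
to it gives a valuation $w_k$ of $F_k$, trivial on $F_{k-1}$, whose values span
$A_k$. By Abhyankar's inequality again, its residue field is algebraic over
$F_{k-1}$. Inductively, define a valuation $v_k$ of $F_k$ by composing $w_k$ with
an extension of $v_{k-1}$ to this residue field. For large $k$ we obtain a
valuation $v$ of $\C(V)$. The $\Q$-span of its values can be identified with
$\bigoplus A_k$ in such a way that, for each coordinate $g$ of weight $k$,
\[
v(g)-w(g)\in\bigoplus_{h<k}A_h.
\]

Take a basis of each $A_k$. Let $P(T)$ and $Q(T)$ be the determinants of the
matrices with rows $w(y_i)-Tw(x_i)$ and $v(y_i)-Tv(x_i)$ respectively. Multiply
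the columns belonging to $A_k$ by $T^k$, and the $i$-th row by $T^{-l_i-1}$. By
\eqref{e} this multiplies each determinant by $T^{-e}$. The first matrix becomes
its value at $T=1$, and the second becomes the same matrix up to $O(T^{-1})$.
Hence
\[
P(T)=P(1)T^e,\qquad Q(T)=P(1)T^e+O(T^{e-1}).
\]
As $P(a)\neq0$, we have $P(1)\neq0$. So for large $N$ the values $v(\delta_i)$
are independent, and they generate the value group of $\C(\delta)$. Its index in
the group generated by the values of the coordinates is a fixed positive multiple
of $|Q(N)|$. The degree of a field extension is at least its ramification index,
which gives the lower bound in (i).
\end{proof}

\begin{remark}
If $V$ is free then $e\ge1$. Indeed $dx_1\neq0$ on $V$, so the degree in (ii) is
nonzero for $i=1$ and some $j$.

More than one level may be needed. The equation $x^{N^2}+(x+1)^{N^2}=1$
corresponds to the variety
\[
x_2=x_1+1,\quad y_1=x_3,\quad y_2=x_4,\quad y_3+y_4=1.
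\]
A single level gives $e(\Lambda)=3$, whereas the levels $1,1,2,2$ give the
correct value $2$.
\end{remark}

\section{Overdetermined systems}

We now bound the solutions of a system with too many equations. The argument
follows the strategy of Pila and Zannier \cite{PZ}.

\begin{theorem}\label{covering}
For all $n$, $d$ and $\eps>0$ there is $C$ such that the following holds for
$N\ge C$. If $S\subseteq G\times G$ has complexity at most $d$ and dimension less
than $n$, then $S\cap\Gamma_N$ is covered by at most $CN^\eps$ hypersurfaces
$x^m=b$, with $b\in\C^\times$ and $0<|m|\le C$.
\end{theorem}
\begin{proof}
Let $\Sigma\subseteq\C$ be the strip $|\operatorname{Im}\xi|\le\pi$, and let
\[
A=\{(\mu,\xi,\eta)\in\R^n\times\Sigma^n\times\Sigma^n :
(e^\xi,e^\eta)\in S,\ \eta-N\xi=2\pi i\mu\}.
\]
These sets form a definable family, with $N$ and the coefficients of $S$ as
parameters. We regard $x=e^\xi$ and $y=e^\eta$ as functions on $A$. Every point
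of $S\cap\Gamma_N$ comes from a point of $A$ at which $\mu$ is an integer vector
of height at most $N$.

By cell decomposition, $A$ is a union of boundedly many cells $A'$, each of which
is homeomorphic over its projection to $\R^n$ to the product of that projection
with an open box. Apply Fact~\ref{blocks} to the projections. We get $O(N^\eps)$
blocks $B$, and it is enough to cover the part $A'_B$ of $A'$ lying over each $B$
by boundedly many hypersurfaces of the required kind.

The set $A'_B$ is a topological manifold belonging to a fixed definable family.
Decompose it into boundedly many analytic cells. Those of top dimension are dense
in $A'_B$, and on each of them $\mu$ has generic rank $\dim B$. It remains to
show that for some $C$, and all $N\ge C$, on each such cell some $x^m$ with
$0<|m|\le C$ is constant.

Otherwise choose a counterexample for each $C\in\mathbb N$. Take the fields of
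fractions of the rings of complex-valued real analytic functions on these cells,
with the partial derivatives as derivations, and let $F$ be a non-principal
ultraproduct of them. The field of constants $F^\Delta$ is an ultrapower of $\C$.
It contains the infinite integer $N$, which is transcendental over $\Q$. No $x^m$
with $m\in\Z^n\minus\{0\}$ is constant, and
\[
\frac{\partial y_i}{y_i}-N\frac{\partial x_i}{x_i}=\partial(2\pi\sqrt{-1}\,\mu_i)
\qquad(\partial\in\Delta).
\]
So by Lemma~\ref{power}, the field $E=F^\Delta(x,y,\mu)$ has transcendence degree
at least $n+\dim B$ over $F^\Delta$. On the other hand $(x,y)$ lies on $S$, and
$\mu$ lies on an algebraic set of bounded degree and of dimension $\dim B$. So
this transcendence degree is at most $\dim S+\dim B$, a contradiction.
\end{proof}

\begin{remark}
Questions of this kind for products of two curves are studied in
\cite{BH,Boxall}, where finiteness is the aim. We need only the power saving, but
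we need it uniformly in $S$.
\end{remark}

\section{Points on the graph of a power map}

Let $V\subseteq G\times G$ be irreducible of dimension $n$, and let $f$ be a
Laurent polynomial which does not vanish identically on $V$. Suppose $N$ is such
that $\delta$ is dominant on $V$. We write $U(f)$ for the set of smooth points of
$V$ at which $f\neq0$ and $\delta$ is \'etale. The complement $V\minus U(f)$ has
complexity bounded independently of $N$, because the \'etale condition is
expressed by the forms $dy_i/y_i-N\,dx_i/x_i$.

\subsection{Lost points}

Let $K\subseteq\C$ be a countable algebraically closed field over which $V$ and
$f$ are defined, and let $c_1,\dots,c_n\in\C$ be algebraically independent over
$K$. For $1\le j\le n$ put
\[
Z_j=\{p\in U(f): \delta_i(p)=1\text{ for }i<j,\ \delta_i(p)=c_i\text{ for }i>j\}.
\]
This is a smooth curve, possibly empty or reducible. It is closed in $U(f)$, and
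$\delta_j$ is \'etale on it. Let $\overline Z_j$ be its smooth projective model.

\begin{definition}
A point $q\in\overline Z_j\minus Z_j$ is \emph{lost} if $\delta_j(q)=1$. Its
\emph{multiplicity} is $\rho(q)=\ord_q(\delta_j-1)$.
\end{definition}

We show that each lost point lies over a solution of an overdetermined system,
and has high contact with it. First we list the systems which can occur.

Let $\mathcal Y$ be the following finite set of varieties over $K$. It contains
$Y_0=V\minus U(f)$, and we put $n(Y_0)=n-1$. Next, for each choice of $n+1$ of
the $2n$ coordinates, fix a nonzero polynomial over $K$ in those coordinates, of
bounded complexity, which vanishes on $V$. Select a nonempty set of terms from
each of these polynomials, and let $Y$ be the common zero set of the resulting
sums. We put all such $Y$ into $\mathcal Y$, with $n(Y)=n$. In all cases
$\dim Y\le n(Y)$, and the size of $\mathcal Y$ and the complexities of its
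members are bounded in terms of those of $V$ and $f$.

For a subgroup $M\le\Z^n$ with a chosen basis $m_1,\dots,m_r$, write
\[
\pi_M(x,y)=(x^{m_1},\dots,x^{m_r},y^{m_1},\dots,y^{m_r}).
\]
Let $S(Y,M)$ be the Zariski closure of the set of points of $\pi_M(Y)$ over which
the fibre in $Y$ has dimension greater than $n(Y)-r$. Then $\dim S(Y,M)<r$. We
identify $\Z^j$ with $\Z^j\times\{0\}\subseteq\Z^n$.

\begin{lemma}\label{contact}
For all $n$ and $d$ there is $C$ with the following property. Suppose that $V$
and $f$ have complexity at most $d$, that $N\ge C$, and that
$q\in\overline Z_j$ is lost. Then there are $Y\in\mathcal Y$ and a nonzero
subgroup $M\le\Z^j$, with a basis of vectors of norm at most $C$, such that:
\begin{enumerate}[(i)]
\item $\pi_M$ extends to $q$, and $\pi_M(q)$ is a $K$-point of $S(Y,M)$;
\item $\ord_q(x^m-x^m(q))\ge\rho(q)/C$ for all $m\in M$.
\end{enumerate}
\end{lemma}
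\begin{proof}
Suppose not, and choose a counterexample for each $C\in\mathbb N$. We may assume
that $j$ is the same in all of them.

In each counterexample let $L$ be the algebraic closure of
$K(c_{j+1},\dots,c_n)$. The point $q$ is defined over $L$, and the branch of the
curve at $q$ is a point $p=(x,y)$ of $V$ over $L((s))$. This field carries the
derivation $\partial_0=s\,d/ds$ and, for $i>j$, the derivation
$\partial_i=\partial/\partial c_i$ over $K$, acting on coefficients. None of them
decreases the order of a series.

Take a non-principal ultraproduct of all these data, keeping the same notation
for $N$, $\rho=\rho(q)$, $K$, $L$ and $p$. Let $E$ be the ultraproduct of the
fields $L((s))$. Coarsen the valuation $\ord$ on $E$ to a valuation $v$ with
maximal ideal
\[
\mathfrak m=\{a\in E:\ord a\ge\rho/h\text{ for some }h\in\mathbb N\}.
\]
Let $F$ be the field of fractions of the graded ring of $v$, and write
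$\bar a\in F$ for the initial form of $a\in E^\times$. The valuation is trivial
on $L$, so $K\subseteq L\subseteq F$. The derivations induce a set $\Delta$ of
derivations of $F$, and $\partial\bar a/\bar a$ is the residue of
$\partial a/a$ modulo $\mathfrak m$.

If $\partial_0\bar a=0$, then inspection of the Laurent series shows that
\begin{equation}\label{const}
a\in b(1+\mathfrak m)\quad\text{for some }b\in L^\times,\quad
\text{and so }\bar a=b.
\end{equation}
If $\bar a\in F^\Delta$, then in addition $\partial_ib=0$ for all $i>j$, so
$b\in K$.

For $i\le j$ we have $\ord(\delta_i(p)-1)\ge\rho$, and for $i>j$ we have
$\delta_i(p)=c_i$. Therefore, for $\partial\in\Delta$,
\begin{equation}\label{ode}
\frac{\partial\bar y_i}{\bar y_i}-N\frac{\partial\bar x_i}{\bar x_i}=
\begin{cases}
1/c_i&\text{if }i>j\text{ and }\partial=\partial_i,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Let $\bar p=(\bar x,\bar y)$ and $M=\{m\in\Z^j:\bar x^m\in F^\Delta\}$, and let
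$r=\rk M$. By \eqref{ode}, $\bar y^m$ is also constant for $m\in M$. So
$\pi_M(\bar p)$ is a $K$-point.

Again by \eqref{ode}, the derivations $\partial_{j+1},\dots,\partial_n$ are
linearly independent on $F^\Delta(\bar p)$, and $\partial_0$ is independent of
them unless it kills $\bar p$. The constant $N$ is transcendental over $\Q$.
Applying Lemma~\ref{power} to the first $j$ pairs of coordinates, we obtain
\begin{equation}\label{td}
\td(K(\bar p)/K)\ge
\begin{cases}
n-r+1&\text{if }\partial_0\bar p\neq0,\\
n-r&\text{if }\partial_0\bar p=0.
\end{cases}
\end{equation}

When a polynomial over $K$ vanishes at $p$, the sum of its terms of least
valuation vanishes at $\bar p$. So $\bar p$ lies on some $Y\in\mathcal Y$ with
$n(Y)=n$. If $\partial_0\bar p\neq0$ we use this $Y$. If $\partial_0\bar p=0$,
then by \eqref{const} the branch has a limit in $G\times G$ at $s=0$, and
$\bar p$ is this limit. It lies on $V$, but not in $U(f)$, because $q\notin Z_j$
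and $Z_j$ is smooth and closed in $U(f)$. In this case we use $Y=Y_0$.

In both cases \eqref{td} shows that the fibre of $Y$ over $\pi_M(\bar p)$ has
dimension greater than $n(Y)-r$. So $M\neq0$ and $\pi_M(\bar p)\in S(Y,M)$. By
\eqref{const} applied to a basis of $M$, conditions (i) and (ii) hold in the
ultraproduct, with some finite constant in place of $C$. They then hold in almost
all the factors, which contradicts their choice.
\end{proof}

\subsection{The main estimate}

\begin{theorem}\label{main}
For all $n$, $d$ and $\eps>0$ there is $C$ such that the following holds. Let
$V\subseteq G\times G$ be free and rotund of dimension $n$, let $f$ be a Laurent
polynomial not vanishing identically on $V$, and suppose both have complexity at
most $d$. Put $D_N=\deg_V(\delta_1,\dots,\delta_n)$. Then there is an integer
$e\ge1$, depending only on $V$, such that for all $N\ge C$ we have
$C^{-1}N^e\le D_N\le CN^e$ and
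\[
D_N-CN^{e-1+\eps}\le|U(f)\cap\Gamma_N|\le D_N.
\]
In particular, once $N$ is large enough in terms of $n$ and $d$, there is a point
$(x,x^N)\in V$ at which $f\neq0$.
\end{theorem}
\begin{proof}
By Fact~\ref{finite} we may restrict to varieties with a fixed degree function.
The conclusions of Theorem~\ref{levels} depend only on this function. So after
one change of coordinates they hold for all our varieties, with the same $e\ge1$
and the same constant.

With $K$ and $c_1,\dots,c_n$ as above, for $0\le j\le n$ let
\[
P_j(f)=\{p\in U(f):\delta_i(p)=1\text{ for }i\le j,\
\delta_i(p)=c_i\text{ for }i>j\}.
\]
These are \'etale points in a single fibre of $\delta$, so $|P_j(f)|\le D_N$. We
prove by induction on $j$ that, for every $\eps>0$ and every bound on the
complexity of $f$,
\begin{equation}\label{induction}
|P_j(f)|\ge D_N-O(N^{e-1+\eps}),
\end{equation}
uniformly in $V$, $f$, $K$ and the $c_i$. The case $j=n$ is the theorem. For
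$j=0$ the fibre is generic, and $|P_0(f)|=D_N$.

Let $j\ge1$. Apply Theorem~\ref{covering} to each of the boundedly many varieties
$S(Y,M)$ allowed by Lemma~\ref{contact}. At a lost point $q$ of $\overline Z_j$
the functions $\delta_1,\dots,\delta_j$ take the value $1$. Since $M\le\Z^j$, the
point $\pi_M(q)$ lies on the graph of the $N$-th power. So we obtain a set
$\mathcal H$ of $O(N^\eps)$ binomials $x^m-b$, with $m\in\Z^j\minus\{0\}$ bounded
and $b\in K$, such that each lost point $q$ satisfies
\begin{equation}\label{order}
\rho(q)\le C\ord_qh\quad\text{for some }h\in\mathcal H.
\end{equation}
Let $Z$ be the union of the components of $Z_j$ on which no member of
$\mathcal H$ vanishes identically, and let $\overline Z$ be its smooth projective
model.

We first bound the degree of $\delta_j$ on $\overline Z$ from below. Since $V$ is
free, no $h\in\mathcal H$ vanishes identically on $V$. Also $h$ is defined over
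$K$ and has bounded complexity, so the induction hypothesis applies to $fh$.
Hence $h$ vanishes at no more than
\[
|P_{j-1}(f)|-|P_{j-1}(fh)|\le D_N-|P_{j-1}(fh)|=O(N^{e-1+\eps})
\]
points of $P_{j-1}(f)$. The points of $P_{j-1}(f)$ at which no $h\in\mathcal H$
vanishes lie on $Z$, and $\delta_j=c_j$ at each of them. Thus
\begin{equation}\label{degree}
\deg(\delta_j|_{\overline Z})\ge D_N-O(N^{e-1+2\eps}).
\end{equation}

Next we bound the lost points. For $i\le j$, the points of $Z$ at which $x_i$
takes a generic value are \'etale points in one fibre of the map
\[
(x_i,\delta_1,\dots,\delta_{j-1},\delta_{j+1},\dots,\delta_n).
\]
By Theorem~\ref{levels}(ii), $x_i$ therefore has degree $O(N^{e-1})$ on
$\overline Z$. So each $h\in\mathcal H$ has $O(N^{e-1})$ zeros on $\overline Z$,
counted with multiplicity. By \eqref{order}, the lost points of $\overline Z$
have total multiplicity $O(N^{e-1+\eps})$.

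The remaining zeros of $\delta_j-1$ on $\overline Z$ lie in $Z$. They are simple,
and they belong to $P_j(f)$. With \eqref{degree} this gives
$|P_j(f)|\ge D_N-O(N^{e-1+2\eps})$. As $\eps$ was arbitrary, \eqref{induction}
follows.
\end{proof}

\begin{remark}
Counting zeros of high order by a function of small degree is in the spirit of
the bounds for greatest common divisors in \cite{CZ}.

Neither hypothesis of the theorem can be dropped. The surface $x_1=x_2$,
$y_2=y_1+1$ is rotund but not free, and it misses every $\Gamma_N$. If $V$ is not
rotund, then Theorem~\ref{covering} applied to a suitable projection puts all of
$V\cap\Gamma_N$ into $O(N^\eps)$ hypersurfaces $x^m=b$, and a generic translate
of $V$ misses every $\Gamma_N$.
\end{remark}

\section{Existential closedness}

We begin with the case of products, which concerns subvarieties of a single
torus.

\begin{corollary}
Let $X,W\subseteq G$ be irreducible with $\dim X+\dim W=n$. Suppose that $X$ lies
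in no coset of a proper subtorus, and that $\dim\phi(X)+\dim\phi(W)\ge r$ for
every surjective homomorphism $\phi:G\to\gm^r$. Then for all sufficiently large
$N$, every translate of $W$ contains the $N$-th power of a point of $X$.
\end{corollary}
\begin{proof}
The varieties $X\times aW$, for $a\in G$, are free and rotund and have bounded
complexity.
\end{proof}

Next we pass to the limit in the model-theoretic sense. Let $\mathcal U$ be a
non-principal ultrafilter on the positive integers, and let $(\mathbb K,\theta)$
be the ultraproduct of the structures $(\C,x\mapsto x^N)$. So $\theta$ is an
endomorphism of $\mathbb K^\times$.

\begin{corollary}\label{ultra}
Let $V\subseteq G\times G$ be a free and rotund variety of dimension $n$ over
$\mathbb K$, defined over a countable subfield $A$. Then there is
$x\in G(\mathbb K)$ such that $(x,\theta(x))$ is generic in $V$ over $A$.
\end{corollary}
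\begin{proof}
Write $V$ as an ultraproduct of complex varieties $V_N$ of bounded complexity. By
Fact~\ref{finite}, almost all the $V_N$ have the same degree function, and by
\L o\'s's theorem it is that of $V$. So almost all of them are free and rotund.
By Theorem~\ref{main}, the graph of $\theta$ meets $V$ outside any given proper
subvariety. Now use the $\aleph_1$-saturation of the ultraproduct.
\end{proof}

\begin{remark}
This is the analogue for $\theta$ of the strong exponential-algebraic closedness
axiom of \cite{Zilber}. It may be compared with the existentially closed fields
with a multiplicative endomorphism studied in \cite{dElbee}, whose axioms, like
those of \cite{HK}, require freeness but not rotundity. We make no claim about
the analogue of Schanuel's conjecture for $\theta$, which would require much more
than Theorem~\ref{covering}.
\end{remark}

Finally we return to exponentiation. An irreducible variety
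$V\subseteq\ga^n\times\gm^n$ of dimension $n$, with coordinates $(z,w)$, is
\emph{additively free} if no $m\cdot z$ with $m\in\Z^n\minus\{0\}$ is constant on
it. It is \emph{rotund} if, for each $M\le\Z^n$, the functions $m\cdot z$ and
$w^m$ for $m\in M$ have transcendence degree at least $\rk M$.

Let $r$ be a rational function with $r(0)=r'(0)=1$, for example $1+z$ or any
non-constant Pad\'e approximant to $\exp$, and put $E_N(z)=r(z/N)^N$. Then $E_N$
converges to $\exp$ uniformly on compact sets.

\begin{corollary}\label{euler}
Let $V\subseteq\ga^n\times\gm^n$ be additively free and rotund of dimension $n$,
and let $V'$ be a proper subvariety. For all sufficiently large $N$ there is a
point $(z,w)\in V\minus V'$ with $w_i=E_N(z_i)$ for each $i$. The number of such
points is at least a positive constant times $N$.
\end{corollary}
\begin{proof}
Let $V_N\subseteq G\times G$ be the Zariski closure of the image of $V$ under the
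rational map
\[
(z,w)\mapsto(r(z_1/N),\dots,r(z_n/N),w).
\]
These varieties have bounded complexity.

By \cite[Proposition~6.2 and Remark~6.3]{Kirby}, rotundity makes the map
$(z,w)\mapsto(w_ie^{-z_i})_i$ open on a dense open subset of $V$. So it has
invertible differential at some smooth point. The same is then true of
$(z,w)\mapsto(w_i/E_N(z_i))_i$ for large $N$. Hence $V_N$ has dimension $n$ and
$\delta$ is dominant on it, which implies that $V_N$ is rotund.

Suppose infinitely many $V_N$ were not free. By Fact~\ref{finite}, a single $x^m$
with $m\neq0$ would be constant on infinitely many of them. Then
$\prod E_N(z_i)^{m_i}$ would be constant on $V$ for infinitely many $N$. In the
limit $m\cdot z$ would be constant, contrary to additive freeness.

The image of $V\minus V'$ contains $V_N\minus\{f_N=0\}$, for some $f_N$ of
bounded complexity which does not vanish identically on $V_N$. Apply
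Theorem~\ref{main} to $V_N$ and $f_N$, and lift the resulting points to $V$.
\end{proof}

\begin{remark}
Any limit in $\ga^n\times\gm^n$ of the points given by Corollary~\ref{euler} is
an exponential point of $V$. So Zilber's conjecture can fail for $V$ only if all
these points leave every compact set as $N$ grows.

Excluding this seems to need arithmetic as well as geometry. Consider the
threefold
\[
(2-z_1)w_1=2+z_1,\qquad 4z_2=-z_1^2,\qquad z_3=2\pi iw_2.
\]
It is free in Zilber's sense, and it is rotund because it projects dominantly to
$\gm^3$. Its exponential points are those with $z_1=2i\tau$, where
$\tan\tau=\tau$, and they have $w_3=\exp(2\pi ie^{\tau^2})$. The conjecture
implies that exponential points are Zariski dense, by the Rabinowitsch trick. So
it implies that $e^{\tau^2}$ is not an integer for infinitely many of the real
numbers $\tau$ with $\tan\tau=\tau$, and we know no proof of this. For the power
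maps the corresponding statement follows from Theorem~\ref{covering}, which
applies because all the integers involved have size polynomial in $N$.
\end{remark}

\end{document}
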